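\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\def\reals{{\mathbb R}}
\def\complex{{\mathbb C}}
\def\proj{{\mathbb P}}
\def\frakg{{\mathfrak g}}
\def\frakk{{\mathfrak k}}
\def\frakp{{\mathfrak p}}
\def\fraka{{\mathfrak a}}
\def\scriptv{{\mathcal V}}
\def\scriptd{{\mathcal D}}
\def\scriptb{{\mathcal B}}
\def\scriptg{{\mathcal G}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\real}{Re}
\newcommand{\norm}[1]{\|#1\|}

\begin{document}

\title{On noisy coherent state measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a compact connected Lie group act irreducibly, and consider the covariant
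measurement generated by a Gibbs state of an element of its Lie algebra.
At every temperature, the Shannon and R\'enyi entropies of the outcome
are smallest for coherent states. The minimizers are classified,
stability of optimal order is proved for the Shannon entropy,
and the classical capacity of the measurement is computed.
\end{abstract}
\maketitle

\section{Statement of principal results}

The outcome of an ideal heterodyne measurement has least entropy when the state measured is
coherent; this is Lieb's theorem \cite{lieb}. Giovannetti, Holevo and Mari \cite{ghm} proved that
coherent states remain optimal when the detector has thermal noise,
that is, when its reference state is a Gibbs state rather than the vacuum.
These are results about the Heisenberg group.
We solve the noisy problem for all compact connected Lie groups.

Let $K$ be such a group, with Haar probability measure $dk$, and let $V$ be an irreducible unitary
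representation, with highest weight $\lambda$ and unit highest weight vector $v$.
The center acts by scalars, so we may and do assume that $K$ is semisimple.
A \emph{state} is a nonnegative operator $\sigma$ on $V$ with trace $1$. It is \emph{coherent} if it is the
projection onto $\complex kv$ for some $k\in K$. Write $\sigma_0$ for the projection onto $\complex v$, and
\[ \delta(\sigma) = 1-\max_{k\in K}\langle kv,\sigma kv\rangle. \]

Let $\frakk$ be the Lie algebra of $K$, and fix $H\in i\frakk$, which acts on $V$ as a self-adjoint operator.
Call $H$ \emph{nondegenerate} if it has a nonzero component in every simple factor;
if $\frakk$ is simple this means only that $H\ne0$. Set
\begin{equation}
Z = \frac{\tr e^H}{\dim V},\qquad N_\sigma(k) = Z^{-1}\tr\big(e^H k\sigma k^{-1}\big).
\end{equation}
By Schur's lemma $\int Z^{-1}k^{-1}e^Hk\,dk=I$. These operators therefore define a measurement,
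and $N_\sigma$ is the probability density of its outcome. Its entropy is
\[ S(\sigma) = -\int_K N_\sigma\log N_\sigma\,dk. \]

We say that $\Phi\in C[0,\infty)\cap C^2(0,\infty)$ is \emph{admissible} if $x^2\Phi''(x)$ is nonnegative
and nondecreasing. The functions $x\log x$ and $x^s/(s-1)$, for $0<s\ne1$, are admissible.
They correspond to the Shannon entropy and to the R\'enyi entropies of all positive orders.

\begin{theorem}\label{thm:main}
For any $K,V,H$, any admissible $\Phi$, and any state $\sigma$,
\begin{equation}\label{eq:main}
\int_K \Phi(N_\sigma)\,dk \le \int_K\Phi(N_{\sigma_0})\,dk.
\end{equation}
If $H$ is nondegenerate and $\Phi''>0$, then equality holds only for coherent states.

If $H$ is nondegenerate then there exist $c,C\in(0,\infty)$, depending on $K,V,H$, such that for every state $\sigma$,
\begin{equation}\label{eq:stability}
c\,\delta(\sigma)\le S(\sigma)-S(\sigma_0)\le C\,\delta(\sigma).
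\end{equation}
\end{theorem}

The extremal values are explicit. After a conjugation, $H$ belongs to the real Cartan subspace $\fraka$,
in which we also place the weights. Let $W$ be the Weyl group and $\rho$ half the sum of the positive roots.
For $\eta\in\fraka$ define
\begin{equation}\label{eq:phi}
\varphi(\eta) = \prod_{\alpha>0}\frac{\alpha\cdot\rho}{\alpha\cdot(\eta+\rho)}\ \cdot\
\frac{\sum_{\tau\in W}\det(\tau)\,e^{\tau(\eta+\rho)\cdot H}}{\sum_{\tau\in W}\det(\tau)\,e^{\tau\rho\cdot H}},
\end{equation}
extended by continuity in $(\eta,H)$ where a denominator vanishes.

\begin{corollary}\label{cor:capacity}
The classical capacity of the measurement $\sigma\mapsto N_\sigma$ is
\begin{equation}
-S(\sigma_0) = \frac{d}{ds}\Big|_{s=1}\log\varphi(s\lambda)-\log\varphi(\lambda).
\end{equation}
\end{corollary}

For a spin $j$ and $H=\beta J_z$, with $d=2j+1$, the capacity is thus
\[ j\beta\coth\frac{d\beta}{2}-\frac{2j}{d}-\log\frac{\sinh(d\beta/2)}{d\sinh(\beta/2)}. \]
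For spins, and more generally for systems of bosons, convexity of $\Phi$ suffices.

\begin{theorem}\label{thm:symmetric}
Let $K=SU(d)$ and let $V$ be a symmetric power of $\complex^d$.
Then \eqref{eq:main} holds for every $H$ and every continuous convex $\Phi$.
\end{theorem}

We do not know whether Theorem~\ref{thm:symmetric} extends to all $K$ and $V$.
Some hypothesis on the reference state is indispensable. If $V$ has spin $1$ and $e^H$ is replaced by
the projection onto the zero weight vector, then $\int N_\sigma^2$ equals $6/5$ for coherent states,
but $9/5$ for that vector.

On replacing $H$ by $\beta H$ and letting $\beta\to\infty$, one obtains \eqref{eq:main} with $e^H$
replaced by the projection onto the top eigenspace of $H$, whatever its dimension.
For regular $H$ this limit is the noiseless problem of Wehrl and Lieb.
That problem was solved for $SU(2)$ and for symmetric representations of $SU(d)$
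by Lieb and Solovej \cite{ls1}, \cite{ls2}, and for all $K$ and integer powers $\Phi$ by Sugita \cite{sugita}.
Stability theorems in the noiseless setting appear in \cite{fnt}, \cite{nrt}, \cite{gfoc}.

Our proof sums second variations over the generators of the symmetry group, in the spirit of \cite{franklieb}.
The difficulty peculiar to the noisy problem is that the state left behind by the measurement
is no longer coherent. This produces a term with the unfavorable sign,
which is controlled in \S\ref{section:moments} by passing to high tensor powers.

\section{Some notation}

Let $G$ be the complexification of $K$. Its Lie algebra is $\frakg=\frakk\oplus\frakp$, where $\frakp=i\frakk$.
Fix an invariant inner product $X\cdot Y$ on $\frakp$, with orthonormal basis $\{X_j\}$, and extend it to a complex
\emph{bilinear} form on $\frakg$. This form is $G$--invariant.
The component in $\frakp$ of $h\in\frakg$ is denoted by $\real h$.
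Each $X\in\frakp$ is $K$--conjugate to a unique point $X_+$ of the closed positive chamber in $\fraka\subset\frakp$.
In an irreducible representation with highest weight $\nu$,
\begin{gather}
\label{eq:top} \text{the largest eigenvalue of $X\in\frakp$ is $\nu\cdot X_+$,}\\
\label{eq:casimir} \textstyle\sum_j X_j^2 = c_\nu I,\quad\text{where } c_\nu=|\nu|^2+2\nu\cdot\rho\ge|\nu|^2.
\end{gather}

Hermitian inner products are linear in the second argument.
Let $\scriptv=V\otimes\complex^{\dim V}$, with $G$ acting on the first factor.
Every state is the partial trace of the projection onto some nonzero $\psi\in\scriptv$,
and we write $N_\psi$, $\delta(\psi)$ for the quantities associated to that state. With $a=e^{H/2}\in G$,
\[ N_\psi(k) = \frac{\norm{ak\psi}^2}{Z\norm{\psi}^2}. \]
This function is bounded above and below by positive constants.
The \emph{moment} $\mu(\psi)\in\frakp$ and the \emph{defect} $\scriptd(\psi)$ are defined by
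\begin{equation}
\mu(\psi)\cdot X = \frac{\langle\psi,X\psi\rangle}{\norm{\psi}^2}\quad (X\in\frakg),
\qquad \scriptd(\psi)=|\lambda|^2-|\mu(\psi)|^2.
\end{equation}
Given $\psi$, define $m:K\to\frakp$ and $h:K\to\frakg$ by
\begin{equation}
m(k)=\mu(ak\psi),\qquad h(k)\cdot X = \frac{\langle ak\psi,akX\psi\rangle}{\norm{ak\psi}^2}.
\end{equation}
Since $h(k)=\Ad(ak)^{-1}m(k)$, invariance of the bilinear form gives
\begin{equation}\label{eq:hh} h\cdot h=|m|^2. \end{equation}

Write the Iwasawa decomposition of $g\in G$ as $g=k\,e^{B(g)/2}\,n$, with $B(g)\in\fraka$.
If $\xi$ is a unit highest weight vector of weight $\nu$, then $\norm{g\xi}^2=e^{\nu\cdot B(g)}$.
Harish-Chandra's formula for the spherical functions of a complex group \cite[Chapter~IV, \S5]{helgason}
states that
\begin{equation}\label{eq:hc}
\int_K e^{\eta\cdot B(ak)}\,dk=\varphi(\eta)\ \text{ for all } \eta\in\fraka.
\end{equation}
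In particular, $Z=\varphi(\lambda)$.

\section{Preliminary lemmas}

The defect vanishes precisely on coherent states \cite{delbourgofox}. We need this fact with a lower bound.

\begin{lemma}\label{lemma:defect}
There exists $c>0$ such that $\scriptd(\psi)\ge c\,\delta(\psi)$ for all $0\ne\psi\in\scriptv$.
If $\delta(\psi)=0$ then $\scriptd(\psi)=0$.
\end{lemma}

\begin{proof}
The second assertion holds because $\mu(v)=\lambda$.
For the first, let $\sigma$ be the state of $\psi$, and use the action of $K$ to arrange that $\mu=\mu(\psi)$
equals $\mu_+$. Then $|\mu|^2\le\lambda\cdot\mu$, by \eqref{eq:top} with $X=\mu$.
Hence $\scriptd(\psi)\ge|\lambda|^2-\lambda\cdot\mu$.
The right-hand side is the expectation in $\sigma$ of the operator which multiplies vectors of weight $\eta$
by $|\lambda|^2-\lambda\cdot\eta$. This number is positive for every weight $\eta\ne\lambda$, because $|\eta|\le|\lambda|$.
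Therefore $\scriptd(\psi)\ge c(1-\langle v,\sigma v\rangle)\ge c\,\delta(\psi)$.
\end{proof}

\begin{lemma}\label{lemma:borel}
Let $V_1,V_2$ be finite-dimensional unitary representations of $K$.
The closure of any $G$--orbit in $\proj(V_1)\times\proj(V_2)$ contains a pair of lines
spanned by highest weight vectors. In particular, the closure of any $G$--orbit in $\proj(\scriptv)$
contains a point whose state is $\sigma_0$.
\end{lemma}

\begin{proof}
The closure of an orbit is a projective variety. By Borel's fixed point theorem it contains a point fixed
by the Borel subgroup. The highest weight vectors in $\scriptv$ have the form $v\otimes e$.
\end{proof}

Let $G$ act diagonally on $\scriptv^{\otimes n}$, and let $\Pi_\nu$ be the orthogonal projection onto
the isotypic component with highest weight $\nu$. The next lemma is a form of the
spectrum estimation theorem of Keyl and Werner \cite{keylwerner}.
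Its proof follows a second moment argument given for the unitary group in \cite{odonnellwright}.

\begin{lemma}\label{lemma:spectrum}
Let $\phi\in\scriptv$ be a unit vector, and $p_\nu=\norm{\Pi_\nu\phi^{\otimes n}}^2$. Then
\begin{equation}
\sum_\nu p_\nu\,\big|n^{-1}\nu-\mu(\phi)_+\big|^2\le c_\lambda/n.
\end{equation}
\end{lemma}

\begin{proof}
Write $\mu=\mu(\phi)$. Taking the expectation of $\sum_jX_j^2$ in $\phi^{\otimes n}$ gives
\[ \sum_\nu p_\nu|\nu|^2\le\sum_\nu p_\nu c_\nu = nc_\lambda+n(n-1)|\mu|^2. \]
Taking the expectation of $X=\mu$ and using \eqref{eq:top} gives
$n|\mu|^2\le\sum_\nu p_\nu\,\nu\cdot\mu_+$.
Expanding the square, we conclude that $\sum_\nu p_\nu|\nu-n\mu_+|^2\le nc_\lambda$.
\end{proof}

\section{An inequality for moments}\label{section:moments}

The vector $h$ is conjugate to $m$ under $G$, but in general not under $K$, so $\real h\cdot X$
can exceed $m_+\cdot X_+$ at individual points. The main step in our analysis shows that
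this does not happen on average.

\begin{proposition}\label{prop:moments}
Let $w:(0,\infty)\to[0,\infty)$ be continuous and nondecreasing.
For any $0\ne\psi\in\scriptv$ and $X\in\frakp$,
\begin{equation}
\int_K w(N_\psi)\,\real h\cdot X\,dk\le\int_K w(N_\psi)\ m_+\cdot X_+\,dk.
\end{equation}
\end{proposition}

When $w(x)=x$ and $SU(d)\times SU(d)$ acts on $\complex^d\otimes\complex^d$, this reduces for pure states to
a case of the majorization of Schmidt coefficients under separable operations \cite{nielsen}, \cite{gg}.

\begin{proof}
Normalize $\norm{\psi}=1$. On $\scriptv^{\otimes n}$ consider the self-adjoint operator
\[ T = X-\sum_\nu(\nu\cdot X_+)\,\Pi_\nu. \]
By \eqref{eq:top}, $T\le0$. For $z\in\complex$ define
\[ \ell(z,k) = n^{-1}\log\norm{ak\,e^{zT}\psi^{\otimes n}}^2-\log Z. \]
The vector inside the norm is holomorphic in $z$ and never vanishes, so $\ell$ is smooth, and is subharmonic in $z$.
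For $\real z\ge0$ the operator $e^{zT}$ is a contraction, and hence $\ell\le\log(\norm{a}^2/Z)$,
where $\norm{a}$ is the operator norm on $V$.

For real $\theta$, the operator $e^{i\theta T}$ is the product of $e^{i\theta X}\in K$
with a unitary operator that commutes with $G$. Consequently
\begin{equation}\label{eq:rotation} \ell(t+i\theta,k)=\ell(t,ke^{i\theta X}). \end{equation}

Choose $\Gamma\in C^1(\reals)$ satisfying $\Gamma'(y)=w(e^y)$. Since $\Gamma$ is convex and nondecreasing,
\[ f(z)=\int_K\Gamma(\ell(z,k))\,dk \]
is subharmonic. It depends only on $t=\real z$, by \eqref{eq:rotation}, and so is a convex function of $t$.
It is bounded above for $t\ge0$. Therefore $f'(0)\le0$.

We have $\ell(0,k)=\log N_\psi(k)$. Because $\Pi_\nu$ commutes with $ak$,
\[ \tfrac12\,\partial_t\ell(0,k)=\real h(k)\cdot X-\sum_\nu p_\nu(k)\,n^{-1}\nu\cdot X_+, \]
where $p_\nu(k)$ are the probabilities of Lemma~\ref{lemma:spectrum} for $\phi=ak\psi/\norm{ak\psi}$.
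By that lemma the sum differs from $m(k)_+\cdot X_+$ by at most $|X|(c_\lambda/n)^{1/2}$.
Insert this into the inequality $f'(0)\le0$ and let $n\to\infty$.
\end{proof}

\section{Second variation}\label{section:variation}

Fix an admissible $\Phi$, and set
\[ w(x)=x^2\Phi''(x),\qquad J(\psi)=\int_K\Phi(N_\psi)\,dk,\qquad M=\max_{\psi\ne0} J(\psi). \]
Then $J$ is a $K$--invariant $C^2$ function on $\proj(\scriptv)$. Writing $\mu=\mu(\psi)$, define
\begin{equation}\label{eq:Edefn}
E(\psi)=\int_K w(N_\psi)\,\big(|m|^2-2\,\mu\cdot\real h+|\mu|^2\big)\,dk.
\end{equation}
Proposition~\ref{prop:moments}, applied with $X=\mu$, gives
\begin{equation}\label{eq:Epositive}
E(\psi)\ge\int_K w(N_\psi)\,|m_+-\mu_+|^2\,dk\ge0.
\end{equation}

Functions on $G$ that satisfy $U(kg)=U(g)$ are functions on the symmetric space $K\backslash G$.
With a suitable normalization of the metric, its Laplace--Beltrami operator is
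\[ \Delta U(g)=\sum_j\frac{d^2}{dt^2}\Big|_{t=0}U(e^{tX_j/2}g). \]
Up to a drift, $\Delta$ generates the continuous measurement of all the $X_j$, which is known to
drive pure states towards coherent ones \cite{khasinkosloff}. We will use only its ellipticity.

\begin{lemma}\label{lemma:pde}
For $0\ne\psi\in\scriptv$, the nonnegative function $U_\psi(g)=\norm{g\psi}^2\big(M-J(g\psi)\big)$ satisfies
\begin{equation}\label{eq:pde}
(c_\lambda-\Delta)U_\psi(g)=\norm{g\psi}^2E(g\psi).
\end{equation}
\end{lemma}

\begin{proof}
Replacing $\psi$ by $g\psi/\norm{g\psi}$, we may assume that $g=1$ and $\norm{\psi}=1$.
By \eqref{eq:casimir}, $c_\lambda-\Delta$ annihilates $\norm{g\psi}^2$.
It remains to show that $u(g)=\norm{g\psi}^2J(g\psi)$ satisfies $\Delta u(1)=c_\lambda u(1)+E(\psi)$.

Set $\Psi(x,y)=y\Phi(x/y)$. For $z\in\complex$ let
\[ x_j(z,k)=Z^{-1}\norm{ak\,e^{zX_j}\psi}^2,\qquad y_j(z)=\norm{e^{zX_j}\psi}^2, \]
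so that $u(e^{zX_j})=\int\Psi(x_j,y_j)\,dk$. This function depends only on $\real z$.
Hence, with $\partial=\partial/\partial z$,
\[ \Delta u(1)=\sum_j\partial^2\big|_{z=0}\int_K\Psi(x_j,y_j)\,dk. \]
At $z=0$ we have $x_j=N_\psi$, $y_j=1$, and
\[ \partial x_j=N_\psi\,h\cdot X_j,\quad \partial y_j=\mu\cdot X_j,\quad
\sum_j\partial^2x_j=c_\lambda N_\psi,\quad \sum_j\partial^2y_j=c_\lambda. \]
At this point the chain rule reads
\[ \partial^2\Psi(x_j,y_j)=\Psi_x\,\partial^2x_j+\Psi_y\,\partial^2y_j
+\Phi''(N_\psi)\,(\partial x_j-N_\psi\,\partial y_j)^2. \]
Sum over $j$ and use Euler's relation $x\Psi_x+y\Psi_y=\Psi$ to obtain
\[ \Delta u(1)=c_\lambda u(1)+\int_K w(N_\psi)\,(h-\mu)\cdot(h-\mu)\,dk. \]
The left-hand side is real, and by \eqref{eq:hh} the real part of the integral is $E(\psi)$.
\end{proof}

\begin{proof}[Proof of the first part of Theorem~\ref{thm:main}]
Let $\psi$ be any maximizer of $J$. Then $U_\psi\ge0$ and $U_\psi(1)=0$,
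while $(c_\lambda-\Delta)U_\psi\ge0$ by \eqref{eq:Epositive} and \eqref{eq:pde}.
Hopf's strong maximum principle forces $U_\psi\equiv0$. Thus $J\equiv M$ on the closure of the orbit
of $\psi$ in $\proj(\scriptv)$. By Lemma~\ref{lemma:borel}, $\sigma_0$ is a maximizer. This is \eqref{eq:main}.

Now suppose that $w>0$ and that $H$ is nondegenerate. Since $U_\psi\equiv0$, the function $E$ vanishes on $G\psi$.
By \eqref{eq:Epositive} and continuity in $k$, $|\mu(a\phi)|=|\mu(\phi)|$ for every $\phi\in G\psi$. Therefore
\[ G'=\{g\in G:\ \scriptd(g\phi)=\scriptd(\phi)\text{ for all }\phi\in G\psi\} \]
is a closed subgroup of $G$ which contains both $K$ and $a$.
Its Lie algebra has the form $\frakk\oplus i\frakk'$, where $\frakk'$ is an ideal in $\frakk$.
In any simple ideal of $\frakk$ we can choose $Y$ with $[H,Y]\ne0$. The component of $\Ad(a)Y$ in $\frakp$
is $\sinh(\tfrac12\ad H)Y$, which is nonzero because $\ad H$ is diagonalizable with real eigenvalues.
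So $\frakk'$ meets every simple ideal nontrivially, and $G'=G$.

Thus $\scriptd$ is constant on $G\psi$. The constant is $0$ by Lemma~\ref{lemma:borel},
and the state of $\psi$ is coherent by Lemma~\ref{lemma:defect}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:capacity}]
The classical capacity of a measurement is the supremum, over finite ensembles of states, of the
mutual information $S(\sum_ip_i\sigma_i)-\sum_ip_iS(\sigma_i)$; see \cite{holevo}.
The first term is nonpositive by Jensen's inequality, and $S(\sigma_i)\ge S(\sigma_0)$ by \eqref{eq:main}.
Equality holds in both for a coherent ensemble with average $I/\dim V$, and one exists by
Schur's lemma and Carath\'eodory's theorem. Finally, \eqref{eq:hc} gives
$\int N_{\sigma_0}^s\,dk=\varphi(s\lambda)/\varphi(\lambda)^s$. Differentiate at $s=1$.
\end{proof}

\section{Compactness}\label{section:compactness}

Here we prove \eqref{eq:stability}. Like the argument of Bianchi and Egnell \cite{bianchiegnell},
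the proof proceeds by contradiction and does not provide a value for $c$.

Take $\Phi(x)=x\log x$, so that $J=-S$ and $w(x)=x$.
Schur's lemma gives $\int N_\psi h\,dk=\mu(\psi)$, so \eqref{eq:Edefn} becomes
\begin{equation}\label{eq:Eentropy}
E(\psi)=\scriptd(\psi)-\int_K N_\psi(k)\,\scriptd(ak\psi)\,dk.
\end{equation}

The defect is a quadratic form in the product vector $\psi\otimes\psi$. Indeed, define
\[ \Omega=|\lambda|^2I-\sum_jX_j\otimes X_j\ \text{ on }\ \scriptv\otimes\scriptv. \]
Each highest weight of $\scriptv\otimes\scriptv$ has the form $\nu=\lambda+\eta$, where $\eta$ is a weight of $V$.
On the corresponding isotypic component, $\Omega$ acts as the scalar $\tfrac12(c_{2\lambda}-c_\nu)$,
which is zero for $\eta=\lambda$ and is positive otherwise. Thus $\xi_\psi=\Omega^{1/2}(\psi\otimes\psi)$ satisfies
\[ \xi_{g\psi}=g\xi_\psi,\qquad \norm{\xi_\psi}^2=\norm{\psi}^4\,\scriptd(\psi). \]
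For $0\ne\psi\in\scriptv$ and arbitrary $\xi$ in the range of $\Omega$, define
\[ R(\psi,\xi)=\frac{\norm{\xi}^2}{\norm{\psi}^2}-Z^{-1}\int_K\frac{\norm{ak\xi}^2}{\norm{ak\psi}^2}\,dk. \]
By \eqref{eq:Epositive}, \eqref{eq:pde} and \eqref{eq:Eentropy},
\begin{equation}\label{eq:pde2}
(c_\lambda-\Delta)U_\psi(g)=R(g\psi,g\xi_\psi)\ge0.
\end{equation}

\begin{lemma}\label{lemma:gap}
Let $H$ be nondegenerate. If $\psi\in\scriptv$ and $\xi\in\operatorname{range}\Omega$ are unit highest weight vectors,
then $R(\psi,\xi)>0$.
\end{lemma}

\begin{proof}
The weight of $\xi$ is $\lambda+\eta$ for some weight $\eta\ne\lambda$ of $V$.
By \eqref{eq:hc}, $R(\psi,\xi)=1-\varphi(\eta)/\varphi(\lambda)$.

The function $\zeta\mapsto\varphi(\zeta-\rho)$ is $W$--invariant by \eqref{eq:phi}.
It is strictly convex by \eqref{eq:hc}, since the range of the continuous map $k\mapsto B(ak)$ contains the orbit $WH$,
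which spans $\fraka$ when $H$ is nondegenerate.
The point $\eta+\rho$ lies in the convex hull of $W(\lambda+\rho)$, because
$(\eta+\rho)\cdot X\le(\lambda+\rho)\cdot X_+$ for all $X\in\fraka$.
It does not belong to $W(\lambda+\rho)$, because $|\eta|\le|\lambda|$ and $\eta\cdot\rho<\lambda\cdot\rho$
imply that $|\eta+\rho|<|\lambda+\rho|$. Hence $\varphi(\eta)<\varphi(\lambda)$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:stability}]
The function $J$ is smooth on the unit sphere of $\scriptv$, and its gradient vanishes at the maximizers $kv\otimes e$.
The squared distance from a unit vector $\psi$ to the set of these is $2-2\sqrt{1-\delta(\psi)}\le2\delta(\psi)$.
Taylor's theorem gives the upper bound.

For the lower bound it suffices, by Lemma~\ref{lemma:defect}, to show that $M-J\ge c\scriptd$.
If this fails then there are unit vectors $\psi_n$ with $\scriptd(\psi_n)>0$ and
$U_{\psi_n}(1)/\scriptd(\psi_n)\to0$. Let $\xi_n=\xi_{\psi_n}/\norm{\xi_{\psi_n}}$.
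Along a subsequence $(\psi_n,\xi_n)$ converges to a pair $(\psi,\xi)$ of unit vectors, with $\xi$ in the range of $\Omega$.
By \eqref{eq:pde2}, $R(g\psi,g\xi)\ge0$ for all $g\in G$.

Let $\scriptb\subset K\backslash G$ be the unit ball centered at the identity coset.
Let $\scriptg$ be the Dirichlet Green's function of $c_\lambda-\Delta$ in $\scriptb$, with pole at the center.
It is positive and integrable.
Since $U_{\psi_n}\ge0$ on the boundary of $\scriptb$, \eqref{eq:pde2} and the maximum principle give
\[ \frac{U_{\psi_n}(1)}{\scriptd(\psi_n)}\ge\int_{\scriptb}\scriptg(g)\,R(g\psi_n,g\xi_n)\,dg. \]
Letting $n\to\infty$, we find that $R(g\psi,g\xi)$ vanishes on $\scriptb$.
Being real analytic in $g$, it vanishes on all of $G$.
The condition $R=0$ defines a closed subset of $\proj(\scriptv)\times\proj(\operatorname{range}\Omega)$.
By Lemma~\ref{lemma:borel} this subset contains a pair of highest weight lines, contradicting Lemma~\ref{lemma:gap}.
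\end{proof}

\section{Symmetric powers}\label{section:symmetric}

The proof of Theorem~\ref{thm:symmetric} is independent of the preceding sections.
Let $V$ be the $q$-th symmetric power of $\complex^d$. By approximation we may assume that $\Phi$ is smooth and convex.
For positive definite $d\times d$ matrices $Y$ define
\[ F_\sigma(Y)=\int_{SU(d)}\Phi\big(\tr(Y^{\otimes q}\,k\sigma k^{-1})\big)\,dk. \]
This is a symmetric function of the eigenvalues of $Y$, which we also write as $F_\sigma(y_1,\dots,y_d)$.
The factor $Z^{-1}$ can be absorbed into $Y$, so we must show that $F_\sigma\le F_{\sigma_0}$.

\begin{lemma}\label{lemma:wave}
If $y_1>y_2$ then
\begin{equation}
F_\sigma(y_1,y_2,y_3,\dots,y_d)\le\frac1{y_1-y_2}\int_{y_2}^{y_1}F_\sigma(s,s,y_3,\dots,y_d)\,ds,
\end{equation}
with equality if $\sigma=\sigma_0$.
\end{lemma}

\begin{proof}
For $(t,x)\in\reals\times\reals^3$ with $|x|<t$, let
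\[ Y(t,x)=\begin{pmatrix}t+x_3&x_1-ix_2\\x_1+ix_2&t-x_3\end{pmatrix}\oplus\operatorname{diag}(y_3,\dots,y_d). \]
Fix $k$ and set $P(t,x)=\tr(Y^{\otimes q}k\sigma k^{-1})$. Write $\Box=\partial_t^2-\Delta_x$.

For $z\in\complex^d$, the function $L=\langle z,Yz\rangle$ is affine in $(t,x)$ and satisfies
$\partial_tL=|\nabla_xL|$. Thus $\Box L^q=0$. The projections onto the vectors $z^{\otimes q}$ span the space of
operators on $V$, so $\Box P=0$. The map $Y\mapsto Y^{\otimes q}$ preserves the order of positive matrices,
so $\partial_tP\ge|\nabla_xP|$. Therefore
\[ \Box\,\Phi(P)=\Phi''(P)\big((\partial_tP)^2-|\nabla_xP|^2\big)\ge0. \]
Equality holds if $\sigma=\sigma_0$, for then $P$ has the form $L^q$.

Integrate over $k$. The function $F_\sigma(Y(t,x))$ is radial in $x$, so
\[ f(t,r)=r\,F_\sigma(t+r,t-r,y_3,\dots,y_d) \]
satisfies $\partial_r^2f-\partial_t^2f\le0$ for $0\le r<t$. Its Cauchy data on $r=0$ are
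$f(t,0)=0$ and $\partial_rf(t,0)=F_\sigma(t,t,y_3,\dots,y_d)$.
The triangle with vertices $(t,r)$ and $(t\pm r,0)$ lies in this region. By d'Alembert's formula,
with $r$ in the role of time,
\[ f(t,r)\le\tfrac12\int_{t-r}^{t+r}\partial_rf(s,0)\,ds, \]
with equality if $\sigma=\sigma_0$. Take $t+r=y_1$ and $t-r=y_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:symmetric}]
Consider $F=F_\sigma-F_{\sigma_0}$ on a cube $[\epsilon,\epsilon^{-1}]^d$.
Among the points at which $F$ is maximal, choose $y$ with $\sum_iy_i$ as small as possible.
Suppose that two coordinates differ, say $y_1>y_2$. By Lemma~\ref{lemma:wave}, $F(y)$ does not exceed the average of
$F(s,s,y_3,\dots,y_d)$ over $s\in[y_2,y_1]$. All of these points are therefore maximizers,
and $s=y_2$ contradicts the choice of $y$.

So all coordinates of $y$ are equal. Then $F_\sigma(y)=\Phi(y_1^q)=F_{\sigma_0}(y)$, and the maximum of $F$ is $0$.
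Since $\epsilon>0$ was arbitrary, $F_\sigma\le F_{\sigma_0}$ everywhere.
\end{proof}

\end{document}
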